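\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^1}
\newcommand{\bB}{\mathbf B}
\newcommand{\bh}{\mathbf h}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\Ha}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\newcommand{\res}{\,\llcorner\,}
\DeclareMathOperator{\sing}{Sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\title[Minimizing maps into the circle]{Minimizing maps into the circle:\\ the vortex set as a free boundary}
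\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study maps from an $n$-dimensional Euclidean domain to the circle which minimize the $p$-energy, $1\le p<2$. For $p>1$ we prove that the singular set is a $C^{1,\alpha}$ submanifold of codimension two outside a closed set of dimension at most $n-3$, which is discrete if $n=3$. Every level set is attached to this submanifold as a $C^{1,\alpha}$ hypersurface with boundary. For $p=1$ the same description holds near every point with a non-flat tangent map invariant in $n-2$ directions. This case contains area minimizing hypersurfaces modulo any integer, with estimates independent of the modulus. Both results follow from a uniqueness and decay theorem for cylindrical tangent maps. The proof extends the analysis of open books with multiplicities, due to De Lellis, Hirsch, Marchese, Spolaor and Stuvard, to books with a continuum of pages.
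\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout the paper $n\ge3$ and $1\le p<2$ are fixed, and $u$ is a map from an open set $\Omega\subset\R^n$ to the unit circle $\Sp\subset\mathbb C$. If $p>1$ we assume $u\in W^{1,p}_{loc}$, and if $p=1$ we assume $u\in BV_{loc}$. The energy of $u$ is the measure
\[
\mu_u:=|\nabla u|^p\,dz\quad(p>1),\qquad
\mu_u:=|D^au|+|D^cu|+d(u^+,u^-)\,\Ha^{n-1}\res J_u\quad(p=1),
\]
where $d$ is the geodesic distance on $\Sp$. We refer to \cite{GMS,BM} for these spaces.

\begin{definition}
The map $u$ is a \emph{minimizer} if $\mu_u(U)\le\mu_v(U)$ whenever $\{u\neq v\}\Subset U\Subset\Omega$. A point is \emph{regular} if, in a neighborhood of it, $u$ takes values in an arc of length less than $\pi$. The other points form the closed set $\sing(u)$.
\end{definition}

Near a regular point $u=e^{i\varphi}$, where the real function $\varphi$ is $p$-harmonic if $p>1$ and of least gradient if $p=1$. In particular, for $p>1$, $\sing(u)$ is the set of discontinuities of $u$. For $s\in\R/2\pi\Z$ the \emph{leaf} $\Sigma_s\subset\Omega\setminus\sing(u)$ is the set $\{u=e^{is}\}$ if $p>1$. If $p=1$ it is given locally by $\partial\{\varphi>s\}$, for the relevant representative of $s$.

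\subsection{Structural results}
Since $p<2$, the vortex $x/|x|$ has finite energy in the plane, and topology forces minimizers to have singularities of codimension two. For $p>1$, Hardt and Lin \cite{HL87} proved that $\dim\sing(u)\le n-2$. In \cite{HL95} they described the planar vortices for $p$ close to $2$. In higher dimensions the finest information known to us is measure-theoretic: the Minkowski estimates of Naber, Valtorta and Veronelli \cite{NVV} and the rectifiability theorem of Vedovato \cite{Ve}. Stern \cite{St} showed that the energy concentrates on stationary varifolds of codimension two as $p\uparrow2$. To our knowledge it has remained open, for every fixed $p$, whether the vortex set of a minimizer is a manifold.

We write $z=(x,y)\in\R^2\times\R^{n-2}$ and $x=\rho e^{i\theta}$.

\begin{definition}
A \emph{vortex cone} is a map which has the form $e^{ig(\theta)}$ in some orthonormal coordinates, where:
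\begin{itemize}
\item if $p>1$, then $g(\theta)=\theta$;
\item if $p=1$, then $g$ is nondecreasing, $g(\theta+2\pi)=g(\theta)+2\pi$, and the measure $dg$ on the circle satisfies $\int e^{i\theta}dg=0$ and is not carried by two antipodal points.
\end{itemize}
An \emph{antipodal jump} is a map equal to two opposite constants on the two sides of a hyperplane.
\end{definition}

\begin{definition}
We say that $\sing(u)$ is a \emph{classical vortex set} in an open set $U$ if:
\begin{itemize}
\item[(i)] $\Gamma:=\sing(u)\cap U$ is an embedded $C^{1,\alpha}$ submanifold of dimension $n-2$;
\item[(ii)] for every $s$, $(\Sigma_s\cap U)\cup\Gamma$ is a $C^{1,\alpha}$ hypersurface with boundary $\Gamma$;
\item[(iii)] at each point of $\Gamma$ the tangent map is unique and is a vortex cone.
\end{itemize}
The exponent $\alpha>0$ will depend only on $n$ and $p$.
\end{definition}

Our first theorem answers the question above.

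\begin{theorem}\label{t:p}
Let $1<p<2$ and let $u$ be a minimizer. There is a relatively closed set $\cS\subset\sing(u)$ of Hausdorff dimension at most $n-3$ such that $\sing(u)$ is a classical vortex set in a neighborhood of each point of $\sing(u)\setminus\cS$. If $n=3$, then $\cS$ is discrete.
\end{theorem}

The closest results for maps concern harmonic maps, that is $p=2$. Hardt and Lin \cite{HL90} proved that the singular set of a minimizer from a four-dimensional domain to $\mathbb S^2$ consists of H\"older curves and isolated points. Mi\'skiewicz \cite{Mi} extended the H\"older regularity to higher dimensions. Cylindrical blow-ups of harmonic maps were studied by Simon \cite{Si95}.

For $p=1$ the vortex cones form an infinite-dimensional family, which can degenerate to an antipodal jump.

\begin{theorem}\label{t:one}
Let $p=1$ and let $u$ be a minimizer. Let $\cF$ be the set of points at which some tangent map is an antipodal jump. There is a set $\cS$ of Hausdorff dimension at most $n-3$ such that $\sing(u)$ is a classical vortex set in a neighborhood of each point of $\sing(u)\setminus(\cS\cup\cF)$.
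\end{theorem}

The set $\cF$ may contain pieces of hypersurfaces, and we prove nothing about its fine structure. In this respect Theorem \ref{t:one} is less complete than Theorem \ref{t:p}. We also do not address regularity beyond $C^{1,\alpha}$.

\begin{remark}
In a ball, a hypersurface without boundary modulo $\ell$ is the jump set of a map $u$ with values in the $\ell$-th roots of unity, and its mass is $\frac{\ell}{2\pi}\mu_u$. If it is area minimizing modulo $\ell$, then $u$ is a minimizer in our sense. Indeed, given a competitor $v$ and $0\le t<2\pi/\ell$, round $e^{it}v$ down to a root of unity $v_t$. Then $v_t$ is a competitor modulo $\ell$, and by the coarea formula the mean of $\mu_{v_t}$ is at most $\mu_v$.

Thus Theorem \ref{t:one} contains the Euclidean case of the free boundary regularity of De Lellis, Hirsch, Marchese, Spolaor and Stuvard \cite{DHMSS}; note that $\cF=\emptyset$ for odd $\ell$. That result goes back to Taylor \cite{Ta} and Simon \cite{Si93} for $\ell=3$, and another proof is due to Minter and Wickramasekera \cite{MW}. For even $\ell$ the set $\cF$ is analyzed in \cite{DHMSS2,MW,MS}. The estimates in these papers depend on $\ell$. Those of Theorem \ref{t:main} below do not.
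\end{remark}

\subsection{Uniqueness of tangent maps}
Both structure theorems are consequences of the following statement.

\begin{theorem}[Uniqueness of cylindrical tangent maps]\label{t:main}
Let $1\le p<2$ and let $u_0$ be a vortex cone. There are $\bar\eps,r_0,C>0$, depending only on $n$, $p$ and $u_0$, with the following property. If $u$ is a minimizer in $B_1$ and
\[
\|u-u_0\|_{L^1(B_1)}\le\bar\eps,\qquad \mu_u(B_1)\le\mu_{u_0}(B_1)+1,
\]
then $\sing(u)$ is a classical vortex set in $B_{r_0}$. Moreover, the tangent map $u_q$ at a point $q\in\sing(u)\cap B_{r_0}$ satisfies
\begin{equation}\label{e:rate}
\int_{B_1}|u(q+rz)-u_q(z)|\,dz\le Cr^\alpha\qquad\text{for }0<r\le r_0 .
\end{equation}
\end{theorem}

\subsection{Plan of the paper and strategy}
We regard the leaves of $u$ as the sheets of a hypersurface of infinite multiplicity, and follow the scheme of \cite{DHMSS}, which builds on \cite{Si93}. Three ideas come from there. The singularities of top dimension all have the same density, so topology places a point of at least that density on every slice transversal to the spine: this is the \emph{no-hole condition}. The positions of these points define a \emph{binding function}, which gives the boundary values of all sheets in the blow-up. Finally, an \emph{average} of the sheets solves a Neumann problem, and this makes the binding function smooth.

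Two steps of \cite{DHMSS} have to be replaced. There, sheets are matched with pages by an induction on their number. Here a leaf is labelled by the value of $u$, and we measure the distance from a cone by a height which controls all leaves at once. The estimates near the spine in \cite{DHMSS} come from the remainder in the monotonicity formula, which sees only an average over the leaves. We obtain them instead by applying the blow-up at the worst point and scale, as in Simon's proof of the Schauder estimates \cite{Si97}. They then play the role of the Harnack inequality in Savin's improvement of flatness \cite{Sa}.

Sections \ref{s:prel} and \ref{s:cones} contain the preliminaries and the classification of cylindrical tangent maps. The decay theorem is stated in Section \ref{s:decay}. Section \ref{s:graph} describes the leaves away from the spine and proves the no-hole condition. The blow-up occupies Sections \ref{s:bu} and \ref{s:lin}, and the estimates on the spine are in Section \ref{s:spine}. The theorems are proved in Sections \ref{s:proofs} and \ref{s:structure}. Two lemmas needed only for $p=1$ are deferred to the appendices.

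\section{Preliminaries}\label{s:prel}

\subsection{Notation and first variation}
We set $V:=\{x=0\}$, identify $\R^2$ with $\mathbb C$, and identify $e^{is}$ with $s\in\R/2\pi\Z$. If $p>1$, $\nu$ denotes the unit normal to the level sets of $u$, which is defined $\mu_u$-a.e. If $p=1$, the coarea formula gives
\[
\mu_u=\int_0^\pi\Ha^{n-1}\res\partial^*E_s\,ds,\qquad E_s:=\{u\in e^{i[s,s+\pi)}\}.
\]
In that case $\nu$ is the normal to $\partial^*E_s$, and integrals involving $\nu$ are understood through this formula. In both cases a minimizer satisfies
\begin{equation}\label{e:stat}
\int(\Div X-p\,\nu\cdot DX\,\nu)\,d\mu_u=0\qquad\text{for all }X\in C^1_c(\Omega;\R^n).
\end{equation}

\subsection{Basic properties of minimizers}
We use the following facts.
\begin{itemize}
\item[(A)] The ratio $\Theta(q,r):=r^{p-n}\mu_u(B_r(q))$ is nondecreasing in $r$. If it is constant, then $u$ is $0$-homogeneous about $q$. Its limit $\Theta(q)$ as $r\downarrow0$ is upper semicontinuous.
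\item[(B)] A sequence of minimizers $u_j$ with locally bounded energies has a subsequence converging in $L^1_{loc}$ to a minimizer $u$, and then $\mu_{u_j}\rightharpoonup\mu_u$.
\item[(C)] In (B), suppose that $u$ takes values in a closed arc $I$ of length less than $\pi$ on $B_r(q)$, and let $I'\supset I$ be an open arc. Then $u_j$ takes values in $I'$ on $B_{r/2}(q)$ for large $j$. In particular, limits of singular points are singular.
\item[(D)] Tangent maps are $0$-homogeneous minimizers. Outside a set $\cS^{n-3}$ of Hausdorff dimension at most $n-3$, every point has a tangent map invariant along a subspace of dimension $n-2$.
\end{itemize}
For $p>1$, (A)--(C) are in \cite{HL87,Lu88,Lu93}; (C) follows from the $\eps$-regularity theorem, which gives locally uniform convergence away from $\sing(u)$. For $p=1$, \eqref{e:stat} says that a varifold of weight $\mu_u$ is stationary. This gives (A), since in the case of equality almost every $E_s$ is a cone. Property (B) is proved as for sets of least perimeter, by gluing along spheres, and (C) is proved in Appendix \ref{a:conf}. Property (D) follows from (A) and (B) by the stratification theorem \cite{Wh97}.

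Near a regular point there is a lift $\varphi$ of oscillation less than $\pi$, unique up to a constant in $2\pi\Z$. On any open set where these lifts patch together, $\mu_u$ equals $|\nabla\varphi|^p\,dz$, or $|D\varphi|$ if $p=1$, and $\varphi$ minimizes this energy among real functions. If $p=1$, every set $\{\varphi>s\}$ then minimizes the perimeter \cite{BDG}.

\section{Tangent maps}\label{s:cones}

The next proposition is the counterpart of the classification of cones in \cite[Section 3]{DHMSS}. For $p$ close to $2$ the fact that vortices have degree $\pm1$ is in \cite{HL95}. The splitting of a singularity of higher degree is an idea of \cite{BCL}.

\begin{proposition}\label{p:cones}
Let $U$ be a $0$-homogeneous minimizer in $\R^n$, invariant along $V$, with $0\in\sing(U)$. Then either $U$ is a vortex cone, or $p=1$ and $U$ is an antipodal jump. In every case the density of $U$ at $0$ equals a constant $\Theta_0=\Theta_0(n,p)$.
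\end{proposition}

\begin{proof}
\emph{The case $p>1$.} The Euler--Lagrange equation gives $U=e^{i(m\theta+c)}$ with $m\in\Z\setminus\{0\}$, and $U$ is a minimizer in $\R^2$ by the usual dimension reduction \cite{HL87}. After a rotation and a reflection, $c=0$ and $m\ge1$. Suppose $m\ge2$ and let $v:=(x^m-1)/|x^m-1|$. Then $|\nabla v|=m|x|^{m-1}/|x^m-1|$. The substitution $w=x^m$ gives
\[
\int_{|x|<R}\big(|\nabla U|^p-|\nabla v|^p\big)=m^{p-1}\int_{|w|<R^m}|w|^{-b}\big(|w|^{-p}-|w-1|^{-p}\big)\,dw,
\]
where $b:=(2-p)(m-1)/m>0$. The last bracket has positive integral over every disc centered at $0$. Writing $|w|^{-b}$ as a superposition of indicator functions of such discs, we see that the right-hand side is at least some $c_0>0$ for all $R\ge1$.

On $\{R<|x|<2R\}$ the phases of $v$ and $U$ differ by $O(R^{-m})$, and their gradients by $O(R^{-m-1})$. Interpolating between them there costs $O(R^{2-p-m})$, which is less than $c_0$ for large $R$. This contradicts minimality, so $m=1$.

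\emph{The case $p=1$.} Let $\kappa$ be the derivative of $\theta\mapsto U(\theta)$, regarded as a real measure on the circle with atoms in $(-\pi,\pi]$. Then $\int d\kappa\in2\pi\Z$, and $\mu_U$ is the superposition of the half-hyperplanes $\{\theta=\text{const}\}$ with weights $|\kappa|$. By \eqref{e:stat}, $\int e^{i\theta}d|\kappa|=0$.

Call a Borel function $0\le\chi\le1$ admissible if $\int\chi\,d\kappa\in2\pi\Z$. In that case $\chi\kappa$ and $(1-\chi)\kappa$ are the derivatives of maps $U_1$ and $U_2$ with $U=U_1U_2$ and $\mu_U=\mu_{U_1}+\mu_{U_2}$. Since $\mu_{vw}\le\mu_v+\mu_w$ for all $v$ and $w$, the map $U_1$ is a minimizer. Hence $\int\chi e^{i\theta}d|\kappa|=0$.

Suppose that $\kappa$ takes both signs, or that $|\int d\kappa|\ge4\pi$. Then some admissible $\chi$ is bounded away from $0$ and $1$. We may add to it any small bounded function with zero integral against $\kappa$. It follows that $e^{i\theta}|\kappa|$ is a constant multiple of $\kappa$. So $\kappa$ is carried by two antipodal points, and $U$ takes two values separated by a hyperplane. Since $0$ is singular, these values are antipodal.

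Otherwise, after a reflection, $\kappa\ge0$ has mass $2\pi$. Then $U$ is a vortex cone or an antipodal jump. Both have density $\pi\omega_{n-1}$.
\end{proof}

We define the closed set
\[
\cV:=\{q\in\sing(u):\Theta(q)\ge\Theta_0\}.
\]
By (C), (D) and Proposition \ref{p:cones},
\begin{equation}\label{e:V}
\sing(u)\setminus\cS^{n-3}\subset\cV .
\end{equation}

\section{Height decay}\label{s:decay}

\begin{definition}[Books]
A \emph{book} $\bB$ consists of orthonormal coordinates $(x,y)$ and a nondecreasing, right-continuous function $\vartheta:\R\to\R$ with $\vartheta(s+2\pi)=\vartheta(s)+2\pi$. If $p>1$ we require $\vartheta(s)-s$ to be constant. The \emph{center} of $\bB$ is the origin of the coordinates, and its \emph{spine} is $\{x=0\}$. Its \emph{pages} and \emph{wedges} are the closed sets
\[
H_s:=\{\theta=\vartheta(s)\},\qquad W_s:=\{\vartheta(s-)\le\theta\le\vartheta(s)\},
\]
each of which contains the spine. We let $u_\bB$ be the map equal to $e^{is}$ on $W_s$. The book is \emph{$\lambda$-open}, for $\lambda>0$, if
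\begin{equation}\label{e:open}
\vartheta(s+\pi-\lambda)-\vartheta(s)\ge\lambda\quad\text{and}\quad\vartheta(s+\lambda)-\vartheta(s)\le\pi-\lambda\qquad\text{for all }s .
\end{equation}
\end{definition}

Every vortex cone is $u_\bB$ for a book which is $\lambda$-open for some $\lambda$. Indeed, the conditions on $dg$ exclude atoms of mass $\pi$ or more, and gaps of length $\pi$ or more in its support. Books are not required to be minimizing or balanced.

\begin{definition}
The \emph{height} of $u$ over $\bB$ in a set $A$ is
\[
\bh(\bB;A):=\operatorname*{ess\,sup}_{z\in A}\ \dist(z,W_{u(z)}).
\]
\end{definition}

Unless stated otherwise, books are centered at $0$, and $q+\bB$ is the translate of $\bB$ centered at $q$. Trivially $\bh(q+\bB;B_r(q))\le r$. We say that $\bB^+$ is \emph{$\delta$-close} to $\bB$ if their coordinates differ by a rotation $O$ with $|O-\mathrm{Id}|\le\delta$, and $\sup|\vartheta^+-\vartheta|\le\delta$. In that case the two heights in $B_r$ differ by at most $C\delta r$. Moreover $\bB^+$ is $(\lambda-2\delta)$-open if $\bB$ is $\lambda$-open. From now on constants depend on $n$, $p$ and $\lambda$.

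\begin{assumption}\label{a:main}
$u$ is a minimizer in $B_4$, $\bB$ is a $\lambda$-open book, $0<\eps\le\eta$, and
\[
\bh(\bB;B_4)\le\eps,\qquad \Theta(q,2)\le\Theta_0+\eta\quad\text{for all }q\in\cV\cap B_2 .
\]
\end{assumption}

\begin{theorem}[Decay estimate]\label{t:decay}
There is $\alpha=\alpha(n,p)>0$ and, for each $\lambda$, there are $\eta,\tau\in(0,\frac12)$ and $C$ with the following property. If Assumption \ref{a:main} holds and $0\in\cV$, then some book $\bB^+$ is $C\eps$-close to $\bB$ and satisfies
\[
\bh(\bB^+;B_{4\tau})\le\tau^{1+\alpha}\eps .
\]
\end{theorem}

\section{Graphical parametrization and no-hole condition}\label{s:graph}

\subsection{The leaves away from the spine}
When we work on the universal cover of $\R^n\setminus V$, we regard $\theta$ as a real variable.

\begin{lemma}\label{l:graph}
There are $\delta_0,C_0>0$ with the following property. Let $u$ be a minimizer in $B_r$, let $\bB$ be $\lambda$-open, and let $\bh(\bB;B_r)\le\eps r$ with $0<\eps\le\delta_0$. Then every point of
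\[
G:=B_{3r/4}\cap\{\rho>C_0\eps r\}
\]
is regular. On the cover of $G$ the local lifts patch into a function $\varphi$ with $\varphi(\rho,\theta+2\pi,y)=\varphi(\rho,\theta,y)+2\pi$. For each $s$ we have $\{\varphi>s\}=\{\theta>\psi_s(\rho,y)\}$, where $\psi_s$ is smooth and
\begin{equation}\label{e:graph}
\rho^l\,|\nabla^l(\psi_s-\vartheta(s))|\le C_0\,\eps r/\rho\qquad(0\le l\le3).
\end{equation}
If $p>1$, the same bounds hold with $\partial_s$ in place of any of the factors $\rho\nabla$.
\end{lemma}

\begin{proof}
Let $C_0$ be large. At almost every point of the cover of $B_r\cap\{\rho>C_0\eps r/2\}$ there is a unique number $\varphi$ with $e^{i\varphi}=u$ and
\begin{equation}\label{e:trap}
\vartheta(\varphi-)-2\eps r/\rho\le\theta\le\vartheta(\varphi)+2\eps r/\rho .
\end{equation}
By the first inequality in \eqref{e:open}, $\varphi$ oscillates by at most $\pi-\lambda$ on each ball $B_{c\rho}(z)$ with $z\in G$, for a small $c=c(\lambda)$. So the points of $G$ are regular, and $\varphi$ is the required lift.

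If $p=1$, then \eqref{e:trap} gives
\[
\{\theta>\vartheta(s)+2\eps r/\rho\}\subset\{\varphi>s\}\subset\{\theta\ge\vartheta(s)-2\eps r/\rho\}.
\]
De Giorgi's regularity theorem \cite{Ma} and the interior estimates for minimal graphs, applied in the balls $B_{c\rho}(z)$, give \eqref{e:graph}.

If $p>1$, we may assume $\vartheta(s)=s$. Then $\varphi$ and $\theta$ are $p$-harmonic and $|\varphi-\theta|\le2\eps r/\rho$. By the interior H\"older estimate for the gradient \cite{Le} and interpolation, $\rho|\nabla(\varphi-\theta)|$ is small. The equation is therefore uniformly elliptic, and the Schauder estimates for $\varphi-\theta$ give \eqref{e:graph}. In both cases we enlarge $C_0$ at the end.
\end{proof}

The graph of $\psi_s$ is $\Sigma_s\cap G$. Almost every point where $\varphi=s$ lies between the graphs of $\psi_{s-}$ and $\psi_s$. Hence a bound on the distance of the leaves from the pages, uniform in $s$, gives a bound on the height.

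\subsection{No holes}

\begin{proposition}\label{p:holes}
In the situation of Lemma \ref{l:graph}, and after decreasing $\delta_0$, for every $|y|\le r/2$ there is $x$ with $|x|\le C_0\eps r$ and $(x,y)\in\cV$.
\end{proposition}

\begin{proof}
Suppose that the disc $\{|x|\le2C_0\eps r\}\times\{y\}$ contained no singular point. Then the local lifts would patch into a single function near it. This is impossible, because $\varphi$ increases by $2\pi$ along the boundary of the disc. So each such disc contains a singular point, which must satisfy $|x|\le C_0\eps r$.

The projection of $\cS^{n-3}$ on $V$ has zero $\Ha^{n-2}$ measure. By \eqref{e:V} the claim holds for almost every $y$, and then for every $y$ since $\cV$ is closed.
\end{proof}

\subsection{Convergence to a book}
For $p=1$, convergence in $L^1$ does not see individual leaves, and a leaf could wander inside a wedge where the limit is constant. The next lemma excludes this.

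\begin{lemma}\label{l:conv}
Let $u_j$ be minimizers in $B_{R_j}$, where $R_j\to\infty$, with locally bounded energies. Suppose that $u_j\to u_\bB$ in $L^1_{loc}(\R^n)$ for a $2\lambda$-open book $\bB$. For large $j$ there are $\lambda$-open books $\bB_j$, with the coordinates of $\bB$, such that the height of $u_j$ over $\bB_j$ tends to $0$ in every ball.
\end{lemma}

\begin{proof}
Since $\dist(z,W_s)\le\rho$ for all $s$, it suffices to work on compact subsets of $\R^n\setminus V$. If $p>1$, the convergence is uniform there and we take $\bB_j=\bB$.

Let $p=1$. By (C), on such sets and for large $j$, the maps $u_j$ have lifts $\varphi_j$ on the cover. These converge in $L^1_{loc}$ to the lift $\varphi$ of $u_\bB$ and satisfy $|\varphi_j-\varphi|<\pi$. Let $s_j\to s$. A subsequence of the perimeter minimizers $\{\varphi_j>s_j\}$ converges to a set $E$ with
\[
\{\theta>\vartheta(s)\}\subset E\subset\{\theta>\vartheta(s-)\}.
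\]
The set $E$ minimizes the perimeter in an open wedge of opening less than $\pi$ containing $W_s\setminus V$. By Lemma \ref{l:wedge}, $E=\{\theta>\theta_0\}$ with $\theta_0\in[\vartheta(s-),\vartheta(s)]$. By De Giorgi's theorem the boundaries converge smoothly.

As the sequence $s_j$ is arbitrary, the leaves of $u_j$ are graphs of functions $\psi_{j,s}$ whose oscillation on compact sets tends to $0$, uniformly in $s$. Let $\bB_j$ be given by $\vartheta_j(s):=\psi_{j,s}(1,0)$. Then the heights tend to $0$. If $s_j\to s$, the limit points of $\vartheta_j(s_j)$ lie in $[\vartheta(s-),\vartheta(s)]$. Hence $\bB_j$ is $\lambda$-open for large $j$.
\end{proof}

\section{Blow-up}\label{s:bu}

Fix $a:=(2-p)/4$. In this section and the next we prove the decay of the height under an extra hypothesis near the spine. The hypothesis will be removed in Section \ref{s:spine}.

\begin{proposition}\label{p:bu}
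There are $\beta=\beta(n,p)\in(0,1]$ and $C_1=C_1(n,p,\lambda)$ such that for every $\tau\in(0,\frac1{100})$ there is $\eps_1>0$ with the following property. Let $u$ be a minimizer in $B_2$ with $0\in\cV$, let $\bB$ be $\lambda$-open, and let $0<\eps\le\eps_1$. Assume that
\begin{equation}\label{e:hyp}
\Theta(q,1)\le\Theta_0+1,\qquad \bh(q+\bB;B_r(q))\le\eps r^{1-a}\qquad\text{for all }q\in\cV\cap B_1,\ r\le1 .
\end{equation}
Then some book $\bB^+$ is $C_1\eps$-close to $\bB$ and satisfies $\bh(\bB^+;B_\tau)\le C_1\eps\tau^{1+\beta}$.
\end{proposition}

We consider a sequence $(u_j,\bB_j,\eps_j)$ satisfying these hypotheses, with $\eps_j\to0$. It suffices to prove the conclusion along a subsequence, with $C_1$ independent of the sequence and of $\tau$. We use the coordinates of $\bB_j$, and for $p>1$ we rotate them so that $\vartheta_j(s)=s$.

\subsection{The binding function}
Fix $\delta\le\delta_0$ with $C_0\delta\le\frac1{10}$, and set
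\[
r_j:=(\eps_j/\delta)^{1/a}=o(\eps_j).
\]
For $q\in\cV\cap B_1$ and $r_j\le r\le1$, Lemma \ref{l:graph} applies to $q+\bB_j$ in $B_r(q)$, with $\eps=\eps_jr^{-a}\le\delta$.

By Proposition \ref{p:holes}, for each $|y|\le\frac15$ we can choose a point $q_j(y)=(x_j(y),y)\in\cV$ with $|x_j(y)|\le C_0\eps_j$. We take $x_j(0)=0$. Suppose $t:=|q_j(y)-q_j(y')|\ge r_j$. Since $q_j(y')$ is singular, Lemma \ref{l:graph} in $B_{2t}(q_j(y))$ gives
\[
|x_j(y)-x_j(y')|\le C_0\eps_j(2t)^{1-a}\le t/5 .
\]
Then $t\le2|y-y'|$. In all cases, therefore,
\begin{equation}\label{e:bind}
|x_j(y)-x_j(y')|\le C\eps_j|y-y'|^{1-a}+r_j .
\end{equation}
Along a subsequence, $x_j/\eps_j$ converges uniformly to a continuous function $\xi$ with $\xi(0)=0$ and $|\xi|\le C_0$. This is the \emph{binding function}.

\subsection{The leaves and their average}
Let $B^+_t:=\{(\rho,y):\rho>0,\ \rho^2+|y|^2<t^2\}$. Using Lemma \ref{l:graph} in $B_1$, define
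\[
f_{j,s}:=\eps_j^{-1}\rho\,(\psi_{j,s}-\vartheta_j(s)),\qquad \bn_{j,s}:=ie^{i\vartheta_j(s)} .
\]
The functions $f_{j,s}$ are bounded in $C^3$ on compact subsets of $B^+_{1/8}$, uniformly in $s$. On such sets they solve
\begin{equation}\label{e:L}
f_{\rho\rho}+\frac{1-p}\rho f_\rho+\Delta_yf+\frac{p-1}{\rho^2}(f_{ss}+f)=0
\end{equation}
up to an error $O(\eps_j)$. For $p=1$ the last term is absent, and this is the linearized minimal surface equation. For $p>1$ we have $\varphi_j=\theta-\eps_jf_{j,\theta}/\rho+O(\eps_j^2)$. The linearization of the $p$-Laplacian at $\theta$ is
\begin{equation}\label{e:Lw}
\Div\Big(\rho^{2-p}\big(\nabla w+(p-2)(\be_\theta\cdot\nabla w)\be_\theta\big)\Big)=0,\qquad \be_\theta:=ie^{i\theta},
\end{equation}
and $w=f/\rho$ solves \eqref{e:Lw} exactly when $f$ solves \eqref{e:L} with $s=\theta$.

If $p>1$, we pass to a subsequence along which $f_{j,s}$ converges to a function $f(s,\rho,y)$. We set $\bn:=ie^{is}$ and call $(f,\bn)$ the \emph{blow-up}. If $p=1$, a \emph{blow-up} is any subsequential limit $(f,\bn)$ of $(f_{j,s_j},\bn_{j,s_j})$, for any sequence $s_j$. Every blow-up solves \eqref{e:L}.

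Fix $(\rho_0,y_0)\in B^+_{1/8}$ and apply Lemma \ref{l:graph} in $B_{4\rho_0}(q_j(y_0))$. There the leaf $\Sigma_s$ lies within $C\eps_j\rho_0^{1-a}$ of the translated page $q_j(y_0)+H_s$. This page is at signed distance $x_j(y_0)\cdot\bn_{j,s}$ from $H_s$. Hence $|f-\xi(y_0)\cdot\bn|\le C\rho_0^{1-a}$ within distance $\rho_0/2$ of $(\rho_0,y_0)$. Since $\xi(y_0)\cdot\bn$ also solves \eqref{e:L}, interior estimates give
\begin{equation}\label{e:f}
|f-\xi\cdot\bn|\le C\rho^{1-a},\qquad|\nabla_{\rho,y}f|\le C\rho^{-a}.
\end{equation}

Now define
\[
\bar f_j:=\int_0^{2\pi}f_{j,s}\,\bn_{j,s}\,ds,\qquad M_j:=\int_0^{2\pi}\bn_{j,s}\otimes\bn_{j,s}\,ds .
\]
For any angle $\theta_0$, the second inequality in \eqref{e:open} shows that $\vartheta_j(s)-\theta_0\in[\frac\lambda4,\pi-\frac\lambda4]$ on an interval of length $\lambda$. Hence $M_j\ge\lambda\sin^2(\lambda/4)\,\mathrm{Id}$. Along a subsequence, $M_j\to M$ and $\bar f_j\to\bar f$ in $C^2_{loc}$. The last term of \eqref{e:L} disappears after multiplication by $\bn$ and integration in $s$. Since \eqref{e:f} holds for every blow-up, we obtain
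\begin{equation}\label{e:av}
\Div(\rho^{1-p}\nabla\bar f)=0,\qquad|\bar f-M\xi|\le C\rho^{1-a},\qquad|\nabla\bar f|\le C\rho^{-a}\qquad\text{in }B^+_{1/8}.
\end{equation}

\subsection{The balancing condition}

\begin{lemma}\label{l:bal}
There is $c\in\R^2$, with $|c|\le C$ and with $c=0$ if $p>1$, such that
\[
\lim_{\sigma\downarrow0}\int\zeta(y)\,\sigma^{1-p}\,\partial_\rho(\bar f-c\rho)(\sigma,y)\,dy=0\qquad\text{for all }\zeta\in C^\infty_c(\{|y|<\tfrac1{10}\}).
\]
\end{lemma}

\begin{proof}
Fix a small $\sigma>0$, and let $\nu_y$ be the component of $\nu$ along $V$. We claim that for large $j$
\begin{equation}\label{e:tube}
\int_{\{\rho<\sigma,\ |y|<1/10\}}|\nu_y|\,d\mu_{u_j}\le C\eps_j\sigma^{2-p-a}.
\end{equation}
Let $t(z):=|x-x_j(y)|$. For $r_j\le r\le2\sigma$, \eqref{e:bind} shows that $\{t\le r\}$ is covered by $Cr^{2-n}$ balls of radius $Cr$ centered on $\cV$. By \eqref{e:hyp} and (A), its energy is at most $Cr^{2-p}$. At a point with $t\ge r_j$, Lemma \ref{l:graph} in $B_{2t}(q_j(y))$ gives $|\nu_y|\le C\eps_jt^{-a}$. Where $t<r_j$ we use $|\nu_y|\le1=\delta^{-1}\eps_jr_j^{-a}$. Summing over dyadic values of $r$ proves \eqref{e:tube}.

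Next, test \eqref{e:stat} with $X=\zeta(y)\chi(\rho)\be$, where $\be\in\R^2$, and let $\chi$ tend to the indicator function of $[0,\sigma]$. The leaves are smooth and transversal to $\{\rho=\sigma\}$. We get
\begin{equation}\label{e:force}
\int\zeta(y)\,F_j(y)\cdot\be\,dy=-p\int_{\{\rho<\sigma\}}(\nu\cdot\be)(\nu_y\cdot\nabla\zeta)\,d\mu_{u_j},
\end{equation}
where $F_j$ is the following boundary term on $\{\rho=\sigma\}$. If $p=1$, it is the sum of the conormals of the leaves:
\[
F_j=\int_0^{2\pi}e^{i\psi_{j,s}}(1+i\sigma\partial_\rho\psi_{j,s})\,ds+O(\eps_j^2).
\]
If $p>1$, it is
\[
F_j=\int_0^{2\pi}\big(|\nabla\varphi_j|^pe^{i\theta}-p|\nabla\varphi_j|^{p-2}\partial_\rho\varphi_j\,\nabla_x\varphi_j\big)\,\sigma\,d\theta .
\]
In the latter formula, the term linear in $w=\varphi_j-\theta$ is
\[
p\sigma^{1-p}\int_0^{2\pi}(w_\theta e^{i\theta}-\sigma w_\rho\be_\theta)\,d\theta=-p\sigma^{1-p}\int_0^{2\pi}\partial_\rho(\rho w)\,\be_\theta\,d\theta .
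\]
So in both cases
\[
F_j=F_j^0+\eps_j\,p\,\sigma^{1-p}\partial_\rho\bar f_j(\sigma,\cdot)+O(\eps_j^2),\qquad F^0_j:=\int_0^{2\pi}e^{i\vartheta_j(s)}ds,
\]
and $F_j^0=0$ if $p>1$. By \eqref{e:tube} and \eqref{e:force},
\[
\limsup_j\Big|\int\zeta\,\big(\eps_j^{-1}F^0_j+p\,\sigma^{1-p}\partial_\rho\bar f_j(\sigma,y)\big)\,dy\Big|\le C\|\nabla\zeta\|_\infty\,\sigma^{2-p-a}.
\]
One choice of $\zeta$ and $\sigma$ shows that $\limsup_j\eps_j^{-1}|F_j^0|\le C$. We let $-c$ be a subsequential limit of $\eps_j^{-1}F_j^0$, and then send $\sigma\downarrow0$.
\end{proof}

\section{Decay for the linear problem}\label{s:lin}

We use the theorem of Fabes, Kenig and Serapioni \cite{FKS}. Let $\omega$ be an $A_2$ weight and let $\mathsf A$ be a symmetric matrix field comparable to $\omega\,\mathrm{Id}$. Then weak solutions of $\Div(\mathsf A\nabla w)=0$ in $H^1(\omega)$ are H\"older continuous in the interior, with norm bounded by their $L^2(\omega)$ norm. The weights $|\rho|^{1-p}$ on $\R\times\R^{n-2}$ and $|x|^{2-p}$ on $\R^n$ belong to $A_2$. If $p>1$, we let $\beta$ be the H\"older exponent for \eqref{e:Lw}. If $p=1$, we set $\beta=1$.

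\begin{lemma}\label{l:lin}
There is a linear map $A:\R^{n-2}\to\R^2$ with $|A|\le C$ and $|\xi(y)-Ay|\le C|y|^2$ for $|y|\le\frac1{50}$. For every blow-up $(f,\bn)$ there is a constant $c_f$, with $|c_f|\le C$, such that
\[
|f-Ay\cdot\bn-c_f\rho|\le C\tau^{1+\beta}\qquad\text{in }B^+_{2\tau},\quad\text{for all }\tau<\tfrac1{100}.
\]
\end{lemma}

\begin{proof}
Let $g:=\bar f-c\rho$, extended evenly in $\rho$. Since $2a<2-p$, \eqref{e:av} shows that $g\in H^1(|\rho|^{1-p})$. Multiply its equation by a smooth test function $\Phi$ and integrate over $\{\rho>\sigma\}$. The boundary term is
\[
\int\sigma^{1-p}\partial_\rho g(\sigma,y)\,\Phi(0,y)\,dy+O(\sigma^{2-p-a}),
\]
which tends to $0$ by Lemma \ref{l:bal}. Thus $g$ is a weak solution across $\{\rho=0\}$, and so are its difference quotients in $y$. By \cite{FKS}, Caccioppoli's inequality and induction, all $y$-derivatives of $g$ are continuous up to $\{\rho=0\}$, with uniform bounds in $B^+_{1/20}$. Hence $\xi=M^{-1}g(0,\cdot)$ is smooth with uniform bounds. We set $A:=D\xi(0)$.

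If $p=1$, then $f$ is a bounded harmonic function with the smooth boundary values $\xi\cdot\bn$, by \eqref{e:f}. The claim is its Taylor expansion at $0$.

If $p>1$, then $M=\pi\,\mathrm{Id}$ and $g=\bar f$. Integrating $\partial_\rho(\rho^{1-p}\bar f_\rho)=-\rho^{1-p}\Delta_y\bar f$ from $\rho=0$ gives $|\bar f_\rho|\le C\rho$. The function $f^1:=\pi^{-1}\bar f\cdot\bn$ is the first Fourier mode of $f$ in $s$. It solves \eqref{e:L}, and
\[
|f^1-Ay\cdot\bn|\le C(\rho^2+|y|^2).
\]
The function $w:=(f-f^1)/\rho$ solves \eqref{e:Lw} off $V$. By \eqref{e:f} and interior estimates, $|w|+\rho|\nabla w|\le C\rho^{-a}$. Again since $2a<2-p$, we have $w\in H^1(\rho^{2-p})$, and the flux through $\{\rho=\sigma\}$ is $O(\sigma^{2-p-a})$. So $w$ is a weak solution across $V$. By \cite{FKS}, $|w(0)|\le C$ and $|w-w(0)|\le C\tau^\beta$ in $B_{2\tau}$. The claim follows with $c_f:=w(0)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:bu}]
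Let $O_j:=\exp(\eps_j\tilde A)$, where $\tilde A(x,y):=(Ay,-A^Tx)$. The spine $O_jV$ is the graph of $\eps_jAy+O(\eps_j^2)$. Away from $V$, the page $O_jH_s$ is the graph of $\eps_jAy\cdot\bn_{j,s}+O(\eps_j^2)$ over $H_s$.

We define $\bB_j^+$ in the coordinates rotated by $O_j$. If $p>1$, we set $\vartheta_j^+(s):=s+\eps_jc_f$. If $p=1$, we let $\vartheta^+_j(s)$ be the angle at which the leaf $\Sigma_s$ crosses the circle $\{\rho=\tau,\ y=0\}$ of the new coordinates. This function is nondecreasing and right-continuous, because the leaves are ordered. Along any sequence $s_j$ defining a blow-up $f$, Lemma \ref{l:lin} gives
\[
\eps_j^{-1}\big(\vartheta^+_j(s_j)-\vartheta_j(s_j)\big)\to f(\tau,0)/\tau=c_f+O(\tau).
\]
In both cases $\bB_j^+$ is $C\eps_j$-close to $\bB_j$ for large $j$.

Fix $\sigma\in(0,\tau)$. By Lemma \ref{l:lin}, for large $j$ and all $s$, the leaf $\Sigma_s$ is within $C\eps_j\tau^{1+\beta}$ of the page $H_s^+$ in $B_{2\tau}\cap\{\rho\ge\sigma/2\}$. For $p=1$ the uniformity in $s$ holds because the sequence $s_j$ is arbitrary. Hence
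\[
\bh(\bB_j^+;B_\tau\cap\{\rho\ge\sigma\})\le C\eps_j\tau^{1+\beta}.
\]

Now let $z=(x,y)\in B_\tau$ with $\rho<\sigma$, so that $z\in B_{2\sigma}(q)$ for $q:=q_j(y)$. By \eqref{e:hyp}, for almost every such $z$,
\[
\dist(z,q+W_{u_j(z)})\le C\eps_j\sigma^{1-a}.
\]
The point $q$ is within $\eps_j(C\tau^2+o(1))$ of the new spine, and the two books are $C\eps_j$-close. Therefore $\dist(z,W^+_{u_j(z)})\le C\eps_j(\sigma^{1-a}+\tau^2)$. Choosing $\sigma$ with $\sigma^{1-a}\le\tau^2$ completes the proof.
\end{proof}

\section{Estimates on the spine}\label{s:spine}

We now show that \eqref{e:hyp} follows from a bound on the height at the unit scale.

\begin{proposition}\label{p:spine}
There are $\eta>0$ and $C$ such that Assumption \ref{a:main} implies
\[
\bh(q+\bB;B_r(q))\le C\eps r^{1-a}\qquad\text{for all }q\in\cV\cap B_1\text{ and }r\le1 .
\]
\end{proposition}

\begin{proof}
Let $D(q):=2-|q|$ and
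\[
N:=\sup\Big\{\Big(\frac{D(q)}r\Big)^{1-a}\bh(q+\bB;B_r(q))\ :\ q\in\cV\cap B_2,\ 0<r\le D(q)\Big\}.
\]
Since the height is at most $r$, we have $N\le2$. We must show that $N\le C\eps$. Assume $N>0$, choose $(q,r)$ at which the quantity in braces is at least $N/2$, and set
\[
m:=r^{-1}\bh(q+\bB;B_r(q))\in(0,1],\qquad R:=\frac{D(q)}{2r}.
\]
By Lemma \ref{l:graph}, $q$ is within $C\eps$ of $V$. Hence $mr\le C\eps$ and $N\le CR^{1-a}\eps$. It remains to bound $R$ by a constant, provided $\eta$ is small.

Translate and dilate so that $q=0$ and $r=1$. The function $D$ changes by at most a factor $2$ on the ball which becomes $B_R$. So the choice of $(q,r)$ gives
\begin{equation}\label{e:worst}
\bh(\bB;B_1)=m,\qquad\bh(q'+\bB;B_t(q'))\le4m\,t^{1-a}\quad\text{for }q'\in\cV\cap B_R,\ t\le R .
\end{equation}
Moreover $\Theta_0\le\Theta(q',t)\le\Theta_0+\eta$ for the same $q'$ and $t$.

\emph{Step one: $m$ is not small.} Let $\tau<\frac1{100}$ and suppose $R\ge2/\tau$. After a dilation by the factor $\tau$, \eqref{e:worst} becomes \eqref{e:hyp} with $\eps=4m\tau^a$. If $4m\le\eps_1(\tau)$, Proposition \ref{p:bu} gives a book which is $4C_1m\tau^a$-close to $\bB$, with height at most $4C_1m\tau^{a}\tau$ in $B_\tau$. Scaling back, we get $m\le Cm\tau^a$. We fix $\tau$ so small that this is absurd. Thus $m\ge m_0:=\eps_1(\tau)/4$ whenever $R\ge2/\tau$.

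\emph{Step two: compactness.} Suppose there are $u_j$ and $\bB_j$ satisfying \eqref{e:worst} with $R_j\to\infty$, $\eta_j\to0$ and $m_j\ge m_0$. We use the coordinates of $\bB_j$. By (A) and (B), a subsequence of $u_j$ converges to a $0$-homogeneous minimizer $U$. By Helly's theorem we may assume that $\vartheta_j$ converges, at the continuity points of the limit, to the angle function of a $\lambda/2$-open book $\bB_\infty$.

By \eqref{e:worst}, the height of $U$ over $\bB_\infty$ in $B_t$ is at most $4t^{1-a}$ for every $t$. Since $U$ is homogeneous, this height is $0$, that is $U=u_{\bB_\infty}$. Lemma \ref{l:conv} then provides books $\bB'_j$ over which the height of $u_j$ tends to $0$ in every ball.

For a large fixed $t$, apply Lemma \ref{l:graph} in $B_t$ to both $\bB_j$ and $\bB_j'$. At $(\rho,y)=(t/2,0)$ the two books approximate the same leaves. Hence, modulo $2\pi$,
\[
\limsup_j\ \sup_s|\vartheta_j(s)-\vartheta_j'(s)|\le Ct^{-a}.
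\]
As $t$ is arbitrary, $m_j=\bh(\bB_j;B_1)\to0$. This contradiction bounds $R$.
\end{proof}

\section{Proofs of Theorem \ref{t:decay} and Theorem \ref{t:main}}\label{s:proofs}

\subsection{Proof of Theorem \ref{t:decay}}
By Proposition \ref{p:spine} and (A), \eqref{e:hyp} holds with $C\eps$ in place of $\eps$. Set $\alpha:=\beta/2$. Proposition \ref{p:bu}, with $4\tau$ in place of $\tau$, gives a book $C\eps$-close to $\bB$ with height at most $C\eps\tau^{1+\beta}$ in $B_{4\tau}$. We fix $\tau$ so that $C\tau^{\alpha}\le1$, and then take $\eta$ small. \qed

\subsection{Proof of Theorem \ref{t:main}}
Write $u_0=u_{\bB_0}$ with $\bB_0$ a $4\lambda$-open book.

\emph{Step one: the initial scale.} Fix a small $\eta'>0$. We claim that there is an integer $j$ with the following property. If $u$ satisfies the hypotheses of the theorem with $\bar\eps=j^{-n-1}$, then $u(\cdot/j)$ satisfies Assumption \ref{a:main} with $\eps=\eta=\eta'$, for some $2\lambda$-open book $\bB$.

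Otherwise, let $u_j$ be the dilated counterexamples. They have locally bounded energies by (A), and they converge to $u_0$ in $L^1_{loc}(\R^n)$. Lemma \ref{l:conv} gives the books. By (C), the singular points of $u_j$ in $B_2$ approach $V$. By (B), the density bound then holds for large $j$. This is a contradiction, and the claim follows. From now on $u$ denotes the dilated map, and $\eps=\eta'$.

\emph{Step two: iteration.} Let $q\in\cV\cap B_1$. By Lemma \ref{l:graph}, $\bh(q+\bB;B_2(q))\le C\eps$. We apply Theorem \ref{t:decay} repeatedly in the balls $B_{2\tau^k}(q)$. The density bound persists by (A). The $k$-th step changes the book by at most $C\eps\tau^{k\alpha}$, so all books stay $\lambda$-open if $\eta'$ is small. They converge to a $\lambda$-open book $\bB_q$, which is $C\eps$-close to $\bB$ and satisfies
\begin{equation}\label{e:final}
\bh(q+\bB_q;B_r(q))\le C\eps r^{1+\alpha}\qquad\text{for }r\le2 .
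\end{equation}
By \eqref{e:trap} and Fubini's theorem, \eqref{e:final} implies \eqref{e:rate} with $u_q=u_{\bB_q}$. So the tangent map at $q$ is unique. It is a vortex cone by Proposition \ref{p:cones}, since $\bB_q$ is $\lambda$-open.

\emph{Step three: the singular set.} Let $V_q$ be the spine of $\bB_q$. By \eqref{e:final} and Lemma \ref{l:graph},
\begin{equation}\label{e:spines}
\dist(q'-q,V_q)\le C\eps|q'-q|^{1+\alpha}\qquad\text{for }q'\in\sing(u)\cap B_1(q).
\end{equation}
By Proposition \ref{p:holes}, every slice $\{y=\text{const}\}$ with $|y|<\frac12$ contains a point $q(y)\in\cV$ within $C\eps$ of $V$. Each $V_q$ makes an angle at most $C\eps$ with $V$. So \eqref{e:spines} shows that $q(y)$ is the only singular point of its slice in $B_{1/2}$. It also shows that $y\mapsto q(y)$ has a first-order expansion at every point, with remainder $C\eps|y-y'|^{1+\alpha}$. This map is therefore $C^{1,\alpha}$, and its image $\Gamma$ coincides with $\sing(u)$ in $B_{1/4}$.

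\emph{Step four: the leaves.} Apply Lemma \ref{l:graph} to \eqref{e:final} at all scales. It shows that $\Sigma_s$ is a single sheet issuing from $\Gamma$. Consider a point of $\Sigma_s$ whose distances from $\Gamma$ and from $q\in\Gamma$ are both comparable to $r$. There the second fundamental form is at most $C\eps r^{\alpha-1}$, and the tangent plane is within $C\eps r^\alpha$ of the page $H_s$ of $\bB_q$.

Taking $r=|q-q'|$, we see that the corresponding pages of $\bB_q$ and $\bB_{q'}$ differ by at most $C\eps|q-q'|^\alpha$. Hence the normal to $\Sigma_s$ is $\alpha$-H\"older up to $\Gamma$, uniformly in $s$. So $\sing(u)$ is a classical vortex set in $B_{1/4}$. Scaling back gives the theorem with $r_0=1/(4j)$. \qed

\section{Proofs of the structure theorems}\label{s:structure}

Let $\Gamma$ be the set of points at which some tangent map is a vortex cone. By (B), Theorem \ref{t:main} applies to a suitable dilation of $u$ about any point of $\Gamma$. So $\sing(u)$ is a classical vortex set near that point, and $\Gamma$ is relatively open in $\sing(u)$. By (C), (D) and Proposition \ref{p:cones},
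\[
\cS:=\sing(u)\setminus(\Gamma\cup\cF)\subset\cS^{n-3},
\]
where $\cF=\emptyset$ if $p>1$. This proves Theorem \ref{t:one}, and Theorem \ref{t:p} except for its last sentence.

Let $n=3$ and $p>1$, and suppose that distinct points $q_j\in\cS$ converge to $q\in\Omega$. Dilate about $q$ by the factors $|q_j-q|^{-1}$. Along a subsequence we obtain a tangent map $U$, and the dilated points converge to a point $q_\infty\in\sing(U)$ with $|q_\infty|=1$. Any tangent map of $U$ at $q_\infty$ is singular and invariant along a line, so it is a vortex cone. Hence, in a small fixed ball centered at $q_\infty$, the dilations of $u$ satisfy the hypotheses of Theorem \ref{t:main} for large $j$, after rescaling. Then $q_j\in\Gamma$, a contradiction. \qed

\appendix

\section{Proof of property (C) for $p=1$}\label{a:conf}

The argument is a variant of the infiltration lemmas for immiscible fluids \cite{Leo}. It plays the role of White's theorem \cite{Wh86} in \cite{DHMSS}.

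Let $I_t$ be the closed $t$-neighborhood of $I$. Fix $\delta>0$ such that $I_\delta\subset I'$ and $|I_\delta|<\pi$. We show that if $u$ is a minimizer in $B_1$ and $v:=d(u,I)$ is small in $L^1(B_1)$, then $v\le\delta$ in $B_{1/2}$.

For $0\le t\le\delta$, let $P_t:\Sp\to I_t$ be the continuous map which is the identity on $I_t$ and affine on the complementary arc. On that arc its slope is at most $1-c$ in absolute value, where $c>0$ depends only on $|I_\delta|$. Set $v_t:=(v-t)^+=d(u,I_t)$. The chain rule gives
\[
\mu_{P_t\circ u}+c\,|Dv_t|\le\mu_u,\qquad d(P_t\circ u,u)\le2v_t .
\]
Comparing $u$ with the map equal to $P_t\circ u$ in $B_r$, we get $c|Dv_t|(B_r)\le2\int_{\partial B_r}v_t$ for almost every $r$. The Sobolev inequality then gives
\[
\|v_t\|_{L^{n/(n-1)}(B_r)}\le C\int_{\partial B_r}v_t .
\]
Let $r_k:=\frac12(1+2^{-k})$, $t_k:=\delta(1-2^{-k})$ and $b_k:=\int_{B_{r_k}}v_{t_k}$. Averaging over $r\in(r_{k+1},r_k)$ and using the H\"older and Chebyshev inequalities, we find
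\[
b_{k+1}\le C2^kb_k\,(2^{k+1}b_k/\delta)^{1/n}.
\]
Hence $b_k\to0$ if $b_0$ is small. \qed

\section{Minimal boundaries in a wedge}

\begin{lemma}\label{l:wedge}
Let $W=\{\theta_1\le\theta\le\theta_2\}$ be a closed wedge, and let $W'\supset W\setminus V$ be an open wedge with edge $V$ and opening less than $\pi$. Suppose that $E\subset W'$ minimizes the perimeter under compactly supported changes in $W'$, and that
\[
W'\cap\{\theta>\theta_2\}\subset E\subset\{\theta>\theta_1\}.
\]
Then $E=W'\cap\{\theta>\theta_0\}$ for some $\theta_0$.
\end{lemma}

\begin{proof}
Compare $E$ with $E\setminus(W\cap B_r\cap\{\rho>\sigma\})$ and let $\sigma\downarrow0$. This bounds the perimeter of $E$ in $W'\cap B_r$ by $Cr^{n-1}$. So the part of the oriented boundary of $E$ lying in $W'$ is a locally integral current $T$ in $\R^n$. It is supported in $W$, and its boundary is $V$ with multiplicity one.

We check that $T$ is area minimizing. Let $T'$ be a competitor. Projecting onto the convex set $W$, we may assume that $T'$ is supported in $W$. Then $T'-T$ is the boundary of an integer-valued $BV$ function $g$ with compact support in $W$. By the coarea formula, the perimeter of $E':=\{\mathbf 1_E+g>0\}$ in $W'$ is bounded by the mass of $T'$, as measures. Replacing $E'$ with $E$ in $\{\rho<\sigma\}$ costs $O(\sigma)$ and produces an admissible competitor for $E$. Hence $T$ is minimizing.

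Since $V$ is a linear subspace, the mass ratio of $T$ at $0$ is monotone. The tangent cones to $T$ at $0$ and at infinity are area minimizing cones with boundary $V$. By the boundary regularity theorem of Hardt and Simon \cite{HS}, such a cone is a half-hyperplane, possibly added to a multiple of the hyperplane containing it. As these cones lie in $W$, they are half-hyperplanes. The mass ratio is therefore constant. So $T$ is itself a cone, and hence a half-hyperplane.
\end{proof}

\end{document}
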